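# Higher rank arithmetic groups are Lipschitz connected below the rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a non-uniform S-arithmetic lattice over any global field, acting on a product X of symmetric spaces and Euclidean buildings of total rank r ≥ 2. We prove that Lipschitz spheres of dimension at most r−2 near a Γ-orbit bound Lipschitz balls near the orbit, and that these balls can be kept away from any prescribed point. It follows that the distortion dimension of Γ is r−1, as Bux and Wortman proposed, and that the Dehn functions of Γ are Euclidean below the rank, as Bestvina, Eskin and Wortman conjectured. It also follows that higher rank lattices have linear divergence, as Druţu, Mozes and Sapir conjectured.

## 1. Introduction

Let K be a number field or a global function field, and let S be a finite nonempty set of places containing the archimedean ones. Let **G** be a connected, absolutely almost simple, K-isotropic K-group. Put

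$$G_v=\mathbf G(K_v),\qquad G=\prod_{v\in S}G_v,\qquad \Gamma=\mathbf G(\mathcal O_S),\qquad r=\sum_{v\in S}\operatorname{rank}_{K_v}\mathbf G .$$

We assume r ≥ 2. By Margulis's arithmeticity theorem, this setting includes, up to commensurability and finite kernels, all non-uniform irreducible lattices in connected higher rank semisimple Lie groups with finite centre.

Let X be the product of the symmetric spaces and Bruhat–Tits buildings of the $G_v$. Fix o ∈ X and put

$$D(x)=d(x,\Gamma o),\qquad X(a)=\{x\in X: D(x)\le a\}.$$

### The problems and previous work

**Divergence.** A finitely generated group has *linear divergence* if there is C such that, for all γ₀, γ₁, γ₂, some path of length at most C d(γ₁,γ₂) joins γ₁ to γ₂ and stays at distance at least d(γ₀,{γ₁,γ₂})/C − C from γ₀. Equivalently, no asymptotic cone has a cut-point [DMS].

Druţu, Mozes and Sapir conjectured this for all irreducible lattices in higher rank semisimple Lie groups. It is known for uniform lattices, and they proved it in ℚ-rank one and for $\mathrm{SL}_n(\mathcal O_S)$ over number fields. Over function fields, Caprace, Dahmani and Guirardel treated twin building lattices [CDG], and Le Boudec treated $\mathrm{SL}_n(\mathcal O_S)$ [LB].

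**Distortion.** Bux and Wortman [BW] call Γ *undistorted up to dimension m* if for each a there are a′ and C with the following property. For k ≤ m, a Lipschitz (k−1)-sphere in X(a) that bounds a ball of volume V in X also bounds a ball of volume at most CV + C in X(a′). They asked whether the largest such m, the *distortion dimension*, is r−1. Bestvina, Eskin and Wortman [BEW, Conjecture 3] and Leuzinger [Le, Conjecture 1(i)] conjectured that Γ has Euclidean Dehn functions in this range.

The best previous results are as follows.

* Γ is undistorted up to dimension 1 (Lubotzky, Mozes and Raghunathan [LMR]).
* Over function fields, Γ is of type $F_{r-1}$ (Bux, Köhl and Witzel [BKW]) and not of type $FP_r$ [BW].
* When all places in S are archimedean, Leuzinger and Young [LY2] proved the distortion statement for chains and the sharp filling inequalities. This followed [Y1] and [LY1].
* Over function fields, Young [Y2] proved the sharp inequalities in K-rank one.
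* In general, polynomial bounds hold for k < |S| [BEW]. Sauer and Weis [SW] recently obtained polynomial bounds in more number field cases, such as $\mathrm{SL}_n(\mathbb Z[1/p])$ with k ≤ n−2. They record the S-arithmetic problem as open.

### Results

**Theorem A.** *For every a ≥ 0 there are a′ and C such that the following holds. Let 1 ≤ k ≤ r−1, let $\alpha:S^{k-1}\to X(a)$ be L-Lipschitz, and let w ∈ X. Then α extends to a CL-Lipschitz map $\beta:B^k\to X(a')$ with*

$$d(w,\beta(B^k))\ \ge\ C^{-1}d(w,\alpha(S^{k-1}))-C .$$

The fillings in [LY2] are controlled in volume rather than in Lipschitz constant. To my knowledge, Theorem A is new even for $\mathrm{SL}_n(\mathbb Z)$, n ≥ 4.

Write $\operatorname{vol}_k\beta=\int_X\#\beta^{-1}(x)\,d\mathcal H^k(x)$.

**Theorem B.** *For every a ≥ 0 there are a′ and C such that the following holds. Let M be a finite simplicial complex of dimension k ≤ r−1, and let β: M → X be Lipschitz. Then there is a Lipschitz map Ψ: β(M) → X(a′), equal to the identity on β(M) ∩ X(a), with $\operatorname{vol}_k(\Psi\circ\beta)\le C\operatorname{vol}_k\beta$.*

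**Theorem C.** *There are a, C and, for all large s, Cs-Lipschitz spheres $\Sigma_s:S^{r-1}\to X(a)$ with the following property. For each a′ and all sufficiently large s, every Lipschitz r-chain in X(a′) with boundary $\Sigma_s$ has volume at least $e^{s/C}$. If K is a function field, there is no such chain.*

Let $\delta^{k-1}_\Gamma$ and $\mathrm{FV}^k_\Gamma$ be the functions that measure fillings of (k−1)-spheres by balls and of (k−1)-cycles by chains.

**Corollary D.** *The distortion dimension of Γ is r−1. For 2 ≤ k ≤ r−1,*

$$\delta_\Gamma^{k-1}(V)\simeq \mathrm{FV}^k_\Gamma(V)\simeq V^{k/(k-1)} .$$

*Over number fields, $\mathrm{FV}^r_\Gamma(V)\succcurlyeq\exp(V^{1/(r-1)})$.*

In particular, Γ has a quadratic Dehn function whenever r ≥ 3. Examples are $\mathrm{SL}_n(\mathbb F_q[t])$ for n ≥ 4 and $\mathrm{SL}_n(\mathbb Z[1/p])$ for n ≥ 3.

**Corollary E.** *Γ has linear divergence, so the Druţu–Mozes–Sapir conjecture holds. Every asymptotic cone of Γ is (r−2)-connected, and remains so when any one point is removed.*

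### Method

We fill α in X and then move each point z of the filling a distance proportional to ρ(z) along a random geodesic ray. The idea of choosing the rays by coning off to random chambers at infinity is due to Leuzinger and Young [LY2].

The main new step is the choice of ρ. Exponential mixing shows that the pairs (z,t) landing far from Γo form a sparse set at every scale. Such a set can be avoided entirely by the graph of a Lipschitz function. This is a dependent version of Lipschitz percolation [DDGHS], and our notion of sparseness is modelled on Gács's (see [DRS]). We also make the construction exactly G-equivariant, which lets us treat all local fields together.

## 2. Preliminaries

The theorems depend on Γo only up to finite Hausdorff distance. We may therefore assume that **G** is simply connected [Ma, I.3.2], with a fixed K-embedding in a special linear group.

The unimodular group G acts properly and cocompactly on the CAT(0) space X, and Γ is a non-uniform lattice in G. Rescale X so that every point is within distance 1 of Go. Write |g| = d(o,go), and let μ be the invariant probability measure on Γ\G. Balls are closed. The letters C and c denote positive constants that depend only on these data and on a, and that may change from line to line.

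Let $\mathcal C$ be the Euclidean cone over the Tits boundary of X. It is a CAT(0) space on which G acts isometrically. The cones over chambers are called *sectors*. Fix an apartment $\mathfrak a\cong\mathbb R^r$ of $\mathcal C$ and a closed sector $\mathfrak a^+\subset\mathfrak a$. We use the following standard facts; see [BH, II.9] and [KL].

**(T1)** There is a G-invariant type map $\theta:\mathcal C\to\mathfrak a^+$. It is isometric on each sector, and on $\mathfrak a$ it is the quotient by the Weyl group.

**(T2)** Every pair of opposite sectors is a G-translate of $(\mathfrak a^+,-\mathfrak a^+)$. For a fixed sector $\mathfrak s$, the sector $g(-\mathfrak a^+)$ is opposite to $\mathfrak s$ for almost every g, because the big Bruhat cell has full measure.

**(T3)** For x ∈ X and $\xi\in\mathcal C$, let $\exp_x\xi$ be the point at distance |ξ| from x in the direction of ξ. The map $\exp_x$ is 1-Lipschitz and is isometric on each sector. Moreover $d(\exp_x\xi,\exp_y\xi)\le d(x,y)$.

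## 3. Mixing

For s ≥ 1 put

$$U_s=\prod_{v\in S}\{g\in G_v:\|g^{\pm1}-1\|_v\le e^{-C_0s}\}.$$

The ball B(o,s+1) is covered by translates hB(o,1) with $\|h^{\pm1}\|\le e^{Cs}$. So we can fix C₀ such that each element of $U_s$ moves each point of B(o,s+1) by at most $e^{-s}$. The Haar measure of $U_s$ is at least $e^{-Cs}$.

Let $m_s$ be normalized Haar measure on $U_s$. Let π be the representation of G on L²(Γ\G), and let π₀ be its restriction to the functions of mean zero.

The next proposition is a form of the known exponential mixing of Γ\G.

**Proposition 3.1.** $\|\pi_0(m_s)\pi_0(g)\pi_0(m_s)\|\le e^{Cs-c|g|}$ *for all g ∈ G and s ≥ 1.*

*Proof.* The operator is a product of commuting contractions, one for each v ∈ S. It therefore suffices to treat a single factor $G_v$. By strong approximation, π₀ has no nonzero $G_v$-invariant vector.

*Case 1: $G_v$ has rank at least 2, or K is a number field.* In rank at least 2, a representation without invariant vectors has, for some p < ∞, a dense set of vectors whose matrix coefficients lie in $L^p$. In rank one and characteristic zero, the same is true of a representation with a spectral gap. For these facts see [GN, Ch. 5] and [Go]. Over number fields, $\pi_0|_{G_v}$ has a spectral gap by [Cl].

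By [CHH], some even tensor power $\pi_0^{\otimes 2j}|_{G_v}$ is therefore tempered, that is, weakly contained in the regular representation λ. For a probability measure ν on $G_v$ and real unit vectors f₁, f₂, Jensen's inequality gives Nevo's transfer estimate

$$\langle\pi_0(\nu)f_1,f_2\rangle^{2j}\le\int\langle\pi_0(g)f_1,f_2\rangle^{2j}d\nu(g)\le\|\lambda(\nu)\|.$$

The right side is monotone in the positive measure ν. The v-component of $m_s$ is at most $e^{Cs}m'$, where m′ is a fixed probability measure that is bi-invariant under a good maximal compact subgroup. Finally $\|\lambda(m'*\delta_g*m')\|\le\Xi(g)\le Ce^{-c|g|}$, where Ξ is the Harish-Chandra function [CHH].

*Case 2: K is a function field and $G_v$ has rank one.* We use the restriction argument of Burger and Sarnak [BS]; compare [AGP]. Let H = SL₂. Since **G** is isotropic, there is a K-homomorphism ι: H → **G** with finite kernel [BT, 7.2]. Let $Y=\mathbf G(K)\backslash\mathbf G(\mathbb A)$, and pick a place v′ ≠ v. By strong approximation, $G_{v'}$ is ergodic on Y.

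Take a symmetric probability measure ν on $G_{v'}$ that is bi-invariant under a compact open subgroup, and whose support contains 1 and generates $G_{v'}$. The $\nu^{*2n}$-averages of a locally constant, compactly supported function on Y converge in L² to its mean. They are uniformly bounded and invariant under one open subgroup, so they also converge pointwise. Hence, for such a function f and for $h\in H(K_v)$,

$$\langle\iota(h)f,f\rangle=\lim_n\int\langle hf_g,f_g\rangle_{L^2(H(K)\backslash H(\mathbb A))}\,d\nu^{*2n}(g),\qquad f_g(y)=f(\iota(y)g).$$

By Drinfeld's proof of the Ramanujan conjecture [Dr] and the theory of Eisenstein series, $L^2(H(K)\backslash H(\mathbb A))$ is the sum of the constants and a tempered representation of $H(K_v)$. So, as a representation of $H(K_v)$, the space L²(Y) is the sum of its invariant vectors and a tempered representation. The invariant vectors are $G_v$-invariant by the Howe–Moore theorem, hence constant. Since L²(Γ\G) embeds in L²(Y), the representation π₀∘ι is tempered.

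As $G_v$ has rank one, we have $G_v=Q\,\iota(T)\,Q$, where Q is compact and symmetric and T is the diagonal subgroup of $H(K_v)$. For q ∈ Q, each vector $\pi_0(q)\pi_0(m_s)f$ is fixed by a subgroup of index at most $e^{Cs}$ in $\mathrm{SL}_2(\mathcal O_v)$. The bound of [CHH] for tempered representations now gives the estimate $e^{Cs}\Xi_H(t)$ for g ∈ Qι(t)Q, which suffices. ∎

For x ∈ X choose $h_x\in G$ with $d(h_xo,x)\le1$. Let $m_{x,s}$ be normalized Haar measure on $h_xU_sh_x^{-1}$, and put $\nu_{x,s}=m_{x,s}*m_{x,s}$. Elements of the support of $\nu_{x,s}$, and their inverses, move each point of B(x,s−1) by at most 1. For a finite set F ⊂ X put

$$E(F,l)=\{\Gamma g: D(gp)>l\text{ for all }p\in F\}.$$

**Lemma 3.2.** *There is κ ≥ 1 with the following property. Let s ≥ 1, d(x,x′) ≥ κs, F ⊂ B(x,s) and F′ ⊂ B(x′,s). Put $l^-=l-e^{-s}$. Then:*

1. $\mu(E(F\cup F',l))\le\mu(E(F,l^-))\,\mu(E(F',l^-))+e^{-s}$.
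2. *If D(x) ≤ s, then* $\nu_{x,s}\{u:\Gamma u\in E(F',l)\}\le\mu(E(F',l^-))+e^{-s}$.

*Proof.* The operators $M=\pi(m_{x,s})$ and $M'=\pi(m_{x',s})$ are self-adjoint, preserve positivity and fix constants. By Proposition 3.1, MM′ has norm at most $e^{Cs-c\kappa s}$ on functions of mean zero. Since D is 1-Lipschitz,

$$1_{E(F,l)}\le M1_{E(F,l^-)},\qquad 1_{E(F',l)}\le M'1_{E(F',l^-)}.$$

Multiplying these inequalities and integrating gives (1) for large κ.

For (2), let ϕ be the density of the image of $m_{x,s}$ in Γ\G. Then

$$\phi\le e^{Cs}\,\#\{\gamma\in\Gamma:d(\gamma x,x)\le2\}\le e^{Cs}\,\#\{\gamma\in\Gamma:|\gamma|\le2s+2\}\le e^{C's}.$$

The second inequality uses D(x) ≤ s. The third uses the discreteness of Γ and the exponential bound on the volume of balls in G. The left side of (2) equals

$$\langle\phi,M1_{E(F',l)}\rangle\le\langle\phi,MM'1_{E(F',l^-)}\rangle\le\mu(E(F',l^-))+e^{C''s-c\kappa s}.$$

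Take κ large. ∎

## 4. Lipschitz graphs near the orbit

Let 1 ≤ k ≤ r−1 and $W\subset\mathbb R^k\times\mathbb R$, and fix an integer N ≥ 1. A map Φ: W → X is *N-regular* if it is N-Lipschitz and, for every t > 0, the preimage of each ball of radius t is a union of N sets of diameter at most Nt.

For a large number Λ ≥ 3, to be chosen in terms of N, put

$$L_j=\Lambda^{(j+1)^2},\qquad s_j=2NL_j .$$

For any map Φ: W → X, define *clusters* in W recursively. The 0-cluster with root p is {p}. A (j+1)-cluster with root p is the union of a j-cluster with root p and a j-cluster with root q, where

$$|p-q|\le L_{j+1},\qquad d(\Phi p,\Phi q)\ge\kappa s_j .$$

For u ∈ G, the maps Φ and uΦ have the same clusters.

**Lemma 4.1.** *Let Λ be large enough. Suppose that Φ is N-regular and that $\mathcal B\subset W$ contains no n-cluster. For every 1-Lipschitz $\varphi:\mathbb R^k\to\mathbb R$ there is a 2-Lipschitz $\rho:\mathbb R^k\to\mathbb R$ with $|\rho-\varphi|\le L_n$ whose graph is at distance greater than 1 from $\mathcal B$.*

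*Proof.* Let $\mathcal B_j$ be the set of roots of j-clusters contained in $\mathcal B$. Thus $\mathcal B_0=\mathcal B$ and $\mathcal B_n=\emptyset$. If $p\in\mathcal B_j\setminus\mathcal B_{j+1}$, then Φ maps $\mathcal B_j\cap B(p,L_{j+1})$ into $B(\Phi p,\kappa s_j)$. For such p, therefore,

$$\mathcal B_j\cap B(p,L_{j+1})\text{ is a union of }N\text{ sets of diameter at most }2\kappa N^2L_j. \tag{4.1}$$

Put $H_j=12\kappa N^3L_j$ and $\epsilon_j=10H_j/L_{j+1}$. Take Λ so large that $\epsilon_j\le2^{-j-1}$ for all j. In particular $H_j\le L_{j+1}/20$.

By downward induction, starting from $\varphi_n=\varphi$, we construct $(1+2^{-j})$-Lipschitz functions $\varphi_j$ such that

$$|t-\varphi_j(z)|\ge L_j\qquad\text{for all }(z,t)\in\mathcal B_j. \tag{4.2}$$

Suppose $\varphi_{j+1}$ is given. The set

$$\mathcal B'=\{(z,t)\in\mathcal B_j:|t-\varphi_{j+1}(z)|\le2H_j\}$$

is disjoint from $\mathcal B_{j+1}$, by (4.2) for j+1. For $y\in\mathbb R^k$, let $\mathcal B'_y$ be the part of $\mathcal B'$ where $|z-y|\le L_{j+1}/10$. Its diameter is at most $\frac35L_{j+1}+4H_j\le L_{j+1}$, so (4.1) applies to it. The function

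$$f_y(z,t)=t-\varphi_{j+1}(z)+\epsilon_j|z-y|$$

is 4-Lipschitz. So $f_y(\mathcal B'_y)$ is covered by N intervals of length $8\kappa N^2L_j$. Since $N(8\kappa N^2+2)L_j<H_j$, there is $t_y\in[0,H_j]$ at distance at least $L_j$ from $f_y(\mathcal B'_y)$. Define

$$\varphi_j(z)=\varphi_{j+1}(z)+\sup_{y\in\mathbb R^k}\bigl(t_y-\epsilon_j|z-y|\bigr).$$

The supremum is $\epsilon_j$-Lipschitz in z and lies in $[0,H_j]$. The terms with $|z-y|>L_{j+1}/10$ are negative and can be dropped. So for $(z,t)\in\mathcal B'$,

$$t-\varphi_j(z)=\inf_{|z-y|\le L_{j+1}/10}\bigl(f_y(z,t)-t_y\bigr).$$

Each term has absolute value at least $L_j$, hence so does the infimum. For $(z,t)\in\mathcal B_j\setminus\mathcal B'$ we have $|t-\varphi_j(z)|\ge H_j\ge L_j$. This proves (4.2).

Let ρ = φ₀. Then $|\rho-\varphi|\le\sum_{j<n}H_j\le L_n$. By (4.2), the graph of ρ is at distance at least $\Lambda/\sqrt5>1$ from $\mathcal B$. ∎

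Now let s be large and suppose diam W ≤ s. Fix a maximal 1-separated set W₀ ⊂ W. Let n(s) be the largest n with $L_n\le\sqrt s$. Given a threshold l, call Φ *blocked* if W₀ contains an n(s)-cluster T such that D > l on Φ(T).

**Proposition 4.2.** *Given N, there are Λ, l and a function ε(s) tending to 0 as s → ∞ such that the following holds for all large s, all W of diameter at most s, and all N-regular Φ: W → X.*

1. *If Φ is not blocked, then every 1-Lipschitz $\varphi:\mathbb R^k\to\mathbb R$ is within $\sqrt s$ of a 2-Lipschitz function ρ with Φ(W ∩ graph ρ) ⊂ X(l+N).*
2. *If D(x) ≤ s and d(x,Φ(W)) ≥ κs, then* $\nu_{x,s}\{u:u\Phi\text{ is blocked}\}\le\varepsilon(s)$.

*Proof.* For (1), apply Lemma 4.1 to $\mathcal B=\{p\in W_0:D(\Phi p)>l\}$. Each point of W ∩ graph ρ is within distance 1 of a point of W₀, and that point cannot lie in $\mathcal B$.

For (2), write n = n(s). Let $c_j$ be the largest number of j-clusters in W₀ with a given root. Then

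$$c_0=1,\qquad c_{j+1}\le(3L_{j+1})^rc_j^2,\qquad \#W_0\le(3L_{n+1}^2)^r.$$

Since $\sum_j2^{-j}(j+1)^2<\infty$, the set W₀ contains at most $\Lambda^{C_12^n}$ n-clusters, where C₁ depends only on r. Enlarge Λ so that $q:=\Lambda^{C_1}e^{-\Lambda/4}<1$.

By invariance of μ, we have μ(E({p},l)) ≤ μ(E({o},l−1)) for every p ∈ X. The right side tends to 0 as l → ∞. Choose l₀ for which it is at most $\frac12e^{-\Lambda/4}$. Put $l_{j+1}=l_j+e^{-s_j}$ and l = l₀ + 2. Since $s_j\ge2^{j+1}\Lambda$, we have $l_j\le l-1$ for all j.

A j-cluster T with root p lies in $B(p,2L_j)$, so $\Phi(T)\subset B(\Phi p,s_j)$. We claim that

$$\mu(E(\Phi(T),l_j))\le\tfrac12e^{-2^j\Lambda/4}.$$

This holds for j = 0 by the choice of l₀. The inductive step is Lemma 3.2(1) at scale $s_j$, together with the inequality $e^{-s_j}\le\frac14e^{-2^{j+1}\Lambda/4}$.

For large s we have $s\ge s_n$. Lemma 3.2(2) then shows that, for each n-cluster T, the $\nu_{x,s}$-probability that D > l on uΦ(T) is at most $\frac12e^{-2^n\Lambda/4}+e^{-s}\le e^{-2^n\Lambda/4}$. Summing over T gives (2), with $\varepsilon(s)=q^{2^{n(s)}}$. ∎

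## 5. Proof of Theorem A

If L ≤ 1, cone α off geodesically to one of its points. Otherwise, after rescaling and a bi-Lipschitz change of variables, we may assume that α: ∂Z → X(a) is 1-Lipschitz, where $Z=[0,R]^k$ and 1 ≤ R ≤ CL. We seek a C-Lipschitz extension to Z.

Geodesic coning gives a C-Lipschitz extension f: Z → X. Put h(z) = 1 + d(z,∂Z). Then D(f(z)) ≤ Ch(z).

Take a finite Whitney triangulation $\mathcal T$ of Z. This means that, for every k-simplex σ and every z ∈ σ, the simplex σ has diameter at most h(z)/20 and contains a ball of radius ch(z). For a vertex y put

$$h_y=h(y),\qquad Z_y=Z\cap B(y,h_y/2),\qquad W_y=Z_y\times[h_y/12,\,h_y].$$

Let $I_y$ consist of the k-simplices meeting $Z_y$ and all their faces. By comparison of volumes, $\#I_y\le C$, and each $I_y$ meets at most C of the sets $I_{y'}$.

### Step 1. An equivariant family of rays

We will choose vectors $\eta_0,\dots,\eta_k\in-\mathfrak a^+$. Given $\omega=(g_\tau)\in G^{\mathcal T}$, with one coordinate for each simplex, define

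$$(F_\omega,P_\omega):Z\to X\times\mathcal C$$

by induction on skeleta. The barycentre $b_\tau$ of τ goes to $(g_\tau o,\,g_\tau\eta_{\dim\tau})$. Each segment from $b_\tau$ to ∂τ goes to a constant speed geodesic.

**Lemma 5.1.** *One can choose the $\eta_j$, finite sets $V_j\subset\mathfrak a^+$ and integers $N_j$, depending only on X, so that the following holds for almost every ω. Each j-simplex of $\mathcal T$ is a union of at most $N_j$ smaller j-simplices, called pieces. Each piece is mapped by $P_\omega$ into one sector. On a piece, $\theta P_\omega$ is affine and sends the vertices to j+1 linearly independent elements of $V_j$.*

*Proof.* Take η₀ ≠ 0 and V₀ = {θη₀}. For 1 ≤ j ≤ k, choose $\eta_j\in-\mathfrak a^+$ outside every subspace spanned by j elements of $V_{j-1}$. This is possible because j < r.

Let τ be a j-simplex and τ′ a piece of ∂τ. Let $\mathfrak s$ be a sector containing $P_\omega(\tau')$, and let $v_1,\dots,v_j$ be the values of $\theta P_\omega$ at the vertices of τ′. These data do not depend on $g_\tau$. By (T2), for almost every $g_\tau$ there is g ∈ G with $g\mathfrak a^+=\mathfrak s$ and $g(-\mathfrak a^+)=g_\tau(-\mathfrak a^+)$.

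By (T1), the map $g^{-1}P_\omega$ equals $\theta P_\omega$ on τ′ and sends $b_\tau$ to $\eta_j$. Apartments are convex. So $g^{-1}P_\omega$ maps the cone from $b_\tau$ over τ′ affinely onto the simplex in $\mathfrak a$ with linearly independent vertices $v_1,\dots,v_j,\eta_j$.

There are finitely many such simplices. Triangulate each of them so that every simplex of the triangulation lies in a Weyl chamber. Pull the triangulations back to obtain the pieces of τ, and let $V_j$ be the set of types of their vertices. Linear independence persists because the affine span of $v_1,\dots,v_j,\eta_j$ misses 0 and θ is a linear isometry on each chamber. ∎

Call such ω *generic*. The element g above can be chosen as a Borel function of the pair of sectors, so $P_\omega(z)$ is measurable in ω.

For i = 2, 3 let $Q_\tau(i)=\{g\in G:d(go,f(b_\tau))\le i\}$. The Haar measures of these sets lie between c and C.

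Suppose that ω is generic and that $g_\tau\in Q_\tau(3)$ for all $\tau\in I_y$. Convexity of the metrics of X and $\mathcal C$, together with the bounded shapes of the simplices, gives the following on $Z_y$:

$$\operatorname{Lip}F_\omega\le C,\qquad d(F_\omega,f(y))\le Ch_y,\qquad \operatorname{Lip}P_\omega\le C/h_y,\qquad c\le|P_\omega|\le C. \tag{5.1}$$

The lower bound on $|P_\omega|$ comes from Lemma 5.1.

Fix a constant C₂ such that the number $s_y=C_2h_y$ satisfies

$$D(f(y))\le s_y,\qquad \operatorname{diam}W_y\le s_y,\qquad d(f(b_\tau),f(y))\le s_y-3\quad(\tau\in I_y).$$

For a constant A, define

$$\Phi_\omega(z,t)=\exp_{F_\omega(z)}\bigl(At\,P_\omega(z)\bigr).$$

Then $\Phi_{u\omega}=u\Phi_\omega$ for all u ∈ G, where $u\omega=(ug_\tau)$.

**Lemma 5.2.** *There are constants A and N such that, for ω as in (5.1), the map $\Phi_\omega|_{W_y}$ is N-regular and $d(f(y),\Phi_\omega(W_y))\ge\kappa s_y$.*

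*Proof.* In this proof C and c do not depend on A. By (T3) and (5.1), the map $\Phi_\omega$ is C(1+A)-Lipschitz on $W_y$, and

$$d(f(y),\Phi_\omega(W_y))\ge(cA-C)h_y .$$

This is at least $\kappa s_y$ for large A.

Let (z,t) and (z′,t′) be points of $W_y$ such that z and z′ lie in the same piece, with barycentric coordinates $\lambda_i$ and $\lambda_i'$ in that piece. Linear independence and the finiteness of $V_k$ give

$$|t\,\theta P_\omega(z)-t'\theta P_\omega(z')|\ge c\sum_i|t\lambda_i-t'\lambda_i'|\ge c'\Bigl(|t-t'|+t\sum_i|\lambda_i-\lambda_i'|\Bigr)\ge c''|(z,t)-(z',t')|.$$

The last step uses $t\ge h_y/12$ and the fact that the piece has diameter at most $h_y$. Since $\exp_{F_\omega(z)}$ is isometric on sectors, (T3) gives

$$d(\Phi_\omega(z,t),\Phi_\omega(z',t'))\ge(c''A-C)\,|(z,t)-(z',t')|.$$

Fix A so large that also c″A − C ≥ 1. At most C pieces cover $Z_y$, so $\Phi_\omega|_{W_y}$ is N-regular for some constant N. ∎

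Fix these A and N, and take Λ, l and ε from Proposition 4.2.

### Step 2. Choosing ω

Choose the $g_\tau$ independently and uniformly in $Q_\tau(2)$. Let h₀ be a large constant. For each vertex y with $h_y\ge h_0$, consider the event that $\Phi_\omega|_{W_y}$ is blocked, with $s=s_y$. This event depends only on the coordinates in $I_y$.

Put $Q(i)=\prod_{\tau\in I_y}Q_\tau(i)$. If u lies in the support of $\nu_{f(y),s_y}$, then $u^{-1}Q(2)\subset Q(3)$. By equivariance and the invariance of Haar measure,

$$\operatorname{vol}\{\omega\in Q(2):\Phi_\omega|_{W_y}\text{ is blocked}\}\le\operatorname{vol}\{\omega\in Q(3):u\Phi_\omega|_{W_y}\text{ is blocked}\}.$$

Integrate over u, and apply Fubini's theorem, Lemma 5.2 and Proposition 4.2(2). The probability of the event is at most

$$\varepsilon(s_y)\operatorname{vol}Q(3)/\operatorname{vol}Q(2)\le C\varepsilon(s_y).$$

Each event shares coordinates with at most C others. So for large h₀, the Lovász local lemma shows that with positive probability none of the events occurs. Fix a generic ω for which none occurs, and write $\Phi=\Phi_\omega$.

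Put δ = 1/(100N²). We may assume that h₀ was taken so large that $\sqrt{s_y}\le\delta h_y$ whenever $h_y\ge h_0$.

### Step 3. Choosing how far to move

Suppose $h_y\ge h_0$. The set $W_y\cap\Phi^{-1}B(w,\delta h_y)$ is a union of N sets of diameter at most $N\delta h_y$. Its image under (z,t) ↦ t + |z−y| is thus covered by N intervals of length $2N\delta h_y$. Since N(2N+2)δ < 1/12, we can choose $t_y\in[h_y/4,h_y/3]$ at distance greater than $\delta h_y$ from this image.

Apply Proposition 4.2(1) to the function $t_y-|z-y|$. We obtain a 2-Lipschitz function $\rho_y$ within $\delta h_y$ of it. Whenever $(z,\rho_y(z))\in W_y$, we have

$$\Phi(z,\rho_y(z))\in X(l+N)\setminus B(w,\delta h_y). \tag{5.2}$$

For $h_y<h_0$, simply put $\rho_y(z)=h_y/4-|z-y|$.

Let $\rho=\max_y\rho_y$, which is 2-Lipschitz. Each z ∈ Z is within $h_y/20$ of some vertex y, so

$$\rho(z)\ge\bigl(\tfrac14-\tfrac1{20}-\tfrac1{100}\bigr)h_y\ge h(z)/6 .$$

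Now let y be a vertex at which the maximum defining ρ(z) is attained. Since $\rho_y(z)>0$, we have $|z-y|<h_y/2$. Hence $h_y/2\le h(z)\le 3h_y/2$, and

$$h_y/12\le\rho(z)\le h_y/2\le h(z).$$

In particular $(z,\rho(z))\in W_y$.

Define β₀(z) = Φ(z,ρ(z)). By (5.1) and the bound ρ ≤ h, the map β₀ is C-Lipschitz on each simplex, hence on Z. Also d(β₀(z),f(z)) ≤ Ch(z).

If the maximizing vertex has $h_y\ge h_0$, then (5.2) applies to β₀(z). Otherwise h(z) ≤ 2h₀, and so D(β₀(z)) ≤ C. Thus β₀(Z) ⊂ X(a′) for a constant a′. In both cases

$$d(w,\beta_0(z))\ge\delta\,(h(z)/2-h_0).$$

It follows that

$$d(w,\alpha(\partial Z))\le d(w,\beta_0(z))+Ch(z)\le C'd(w,\beta_0(z))+C'.$$

Finally, β₀ and α are at distance at most C on ∂Z. Attach a collar ∂Z × [0,R] to Z, and map it by the geodesic homotopy from β₀ to α. This homotopy is C-Lipschitz and stays within distance C of α(∂Z). The enlarged domain is uniformly bi-Lipschitz to Z, so we obtain the required extension. ∎

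## 6. Proof of Theorem B

We adapt the nerve method of Lang and Schlichenmaier [LS] and Young [Y2].

Let E = β(M), and let $\mathfrak m$ be the finite measure $\#\beta^{-1}(x)\,d\mathcal H^k(x)$ on E. Write $\operatorname{lip}\Psi(x)=\limsup_{y\to x}d(\Psi x,\Psi y)/d(x,y)$. Any Lipschitz map Ψ on E satisfies

$$\operatorname{vol}_k(\Psi\circ\beta)\le\int_E(\operatorname{lip}\Psi)^k\,d\mathfrak m. \tag{6.1}$$

**The nerve.** Symmetric spaces, Euclidean buildings and their finite products have finite Nagata dimension [LS, §§2–3]. So there is c₀ ∈ (0,1] such that, for every t > 0, the space X has a cover by sets of diameter at most t in which each ball of radius c₀t meets at most C members.

Put H = 1 + D. For each j ≥ 0 take such a cover with $t=2^j/8$, and keep the members U that meet $\{2^j\le H<2^{j+1}\}$. For these put $t_U=t$ and

$$\psi_U(x)=\max\{0,\,1-2d(x,U)/(c_0t_U)\}.$$

On the support of $\psi_U$, the function H is comparable to $t_U$. Each point has a neighbourhood meeting at most C supports, and $\sum_U\psi_U\ge1$. Normalizing the $\psi_U$ therefore gives a Lipschitz map $g:X\to\mathcal N$ to the nerve, realized with unit simplices, such that

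$$\dim\mathcal N\le C,\qquad \operatorname{lip}g\le C/H.$$

Send each vertex U to a point of Γo within $Ct_U$ of U. Applying Theorem A skeleton by skeleton, extend this to a map $e:\mathcal N^{(k)}\to X(a_1)$ that is $Ct_U$-Lipschitz on each simplex with vertex U. Here a₁ is a constant.

**Projection to the k-skeleton.** We claim that there is a Lipschitz map $p:g(E)\to\mathcal N^{(k)}$ that keeps each point in every closed simplex containing it, and satisfies

$$\int(\operatorname{lip}p)^k\,d(g_*\mathfrak m)\le C\,\mathfrak m(E). \tag{6.2}$$

This is the Federer–Fleming argument. Let j > k. Let E′ be a compact $\mathcal H^j$-null subset of a finite subcomplex of $\mathcal N^{(j)}$, carrying a finite measure $\mathfrak m'$. In each j-simplex Δ, project radially to ∂Δ from a point ξ ∉ E′ chosen in a fixed small ball about the barycentre.

The pointwise Lipschitz constant of this projection is at most C/|x−ξ| at interior points x of Δ, and at most C on $\mathcal N^{(j-1)}$. Since k < j, the average of $|x-\xi|^{-k}$ over ξ is bounded uniformly in x. So we can choose ξ with

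$$\int_{\operatorname{int}\Delta}|x-\xi|^{-k}\,d\mathfrak m'(x)\le C\,\mathfrak m'(\operatorname{int}\Delta).$$

Start with $(g(E),g_*\mathfrak m)$ and $j=\dim\mathcal N$. After each projection, replace E′ by its image, replace $\mathfrak m'$ by the push-forward of $(\operatorname{lip})^k\mathfrak m'$, and decrease j by one. At most C steps are needed, which proves the claim.

**Conclusion.** Let Ψ₁ = e∘p∘g. Every simplex containing p(g(x)) has a vertex U with $t_U$ comparable to H(x). Hence

$$\operatorname{lip}\Psi_1(x)\le C\operatorname{lip}p(g(x)),\qquad d(x,\Psi_1x)\le CH(x).$$

Put χ = min{1, max{0, D−a}}. Let Ψ(x) be the point a fraction χ(x) of the way along the geodesic from x to Ψ₁x. Then Ψ is Lipschitz and fixes E ∩ X(a). It equals Ψ₁ outside X(a+1), and on X(a+1) we have d(x,Ψ₁x) ≤ C. So Ψ(E) ⊂ X(a′) for a constant a′, and lip Ψ ≤ C + lip Ψ₁. Now (6.1) and (6.2) finish the proof. ∎

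## 7. Proof of Theorem C

**The spheres.** As in [LY2], we use a random flat through a point far from the orbit. Since Γ is non-uniform, there is x with D(x) = s. Identify a maximal flat through x with $\mathbb R^r$, so that x = 0.

Fix a finite (1/20)-dense set $Y\subset S^{r-1}$. For y ∈ Y let $e_y:\mathbb R^{r-1}\to S^{r-1}$ be the Riemannian exponential map at y. On W = B(0,s/2) × [s/12, s/2] define

$$\Phi_y(z,t)=24\kappa\,t\,e_y(z/s).$$

These maps are uniformly bi-Lipschitz, hence N-regular for a constant N. Their images are at distance at least 2κs from x. Apply Proposition 4.2 at scale 2s. For large s there is u ∈ G with d(ux,x) ≤ 1 such that no $u\Phi_y$ is blocked. So there are 2-Lipschitz functions $\rho_y$, within s/100 of s/4 − |z|, whose graphs in W are mapped by $u\Phi_y$ into X(l+N).

For $\xi\in S^{r-1}$ put

$$\rho(\xi)=\max\{\rho_y(z):y\in Y,\ |z|\le s/2,\ e_y(z/s)=\xi\}.$$

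Then s/6 ≤ ρ ≤ s/2. The terms with |z| ≥ s/3 are negative, so ρ is Cs-Lipschitz. Define

$$\Sigma_s(\xi)=u\bigl(24\kappa\rho(\xi)\xi\bigr).$$

This is a Cs-Lipschitz sphere in X(l+N). It lies in a maximal flat $\mathcal F$, where it has degree one around each point within distance s of x′ = ux. Also D(x′) ≥ s−1.

**The lower bound.** Split $X=X_\infty\times X_f$ into its archimedean and non-archimedean parts. Likewise write $\mathcal F=\mathcal F_\infty\times\mathcal F_f$ and $x'=(x_\infty,x_f)$.

Let $p_f:X_f\to\mathcal F_f$ be the nearest point projection. Let $O_f\subset\mathcal F_f$ be a product of open alcoves whose closure contains $x_f$. Since $O_f$ is open in $X_f$, we have $p_f^{-1}(O_f)=O_f$.

Use Iwasawa coordinates $\exp(\zeta)\exp(H)x_\infty$ on $X_\infty$, where ζ lies in the sum of the positive root spaces and $\mathcal F_\infty=\{\zeta=0\}$. Write $H=(H_1,\dots,H_m)$ in an orthonormal basis whose first vector lies in the open positive chamber. Define a retraction $\Pi:X\to\mathcal F$ by

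$$\Pi(\zeta,H,y)=\bigl(\log(e^{H_1}+|\zeta|^2),\,H_2,\dots,H_m,\ p_f(y)\bigr).$$

If K is a function field, this means $\Pi=p_f$. Put $O=(-1,1)^m\times O_f$.

Let T be a chain in X(a′) with boundary $\Sigma_s$. For large s, its support is at distance at least s/2 from x′. By degree, Π(supp T) contains O. If K is a function field this is impossible, because then $\Pi^{-1}(O)=O$ lies within a bounded distance of x′.

Suppose K is a number field. On $\Pi^{-1}(O)$ we have $y\in O_f$ and H₁ ≤ 1, while ζ and $H_2,\dots,H_m$ are bounded. At points of $\operatorname{supp}T\cap\Pi^{-1}(O)$ we must therefore have H₁ ≤ −s/2 + C.

With n = exp ζ, the metric of $X_\infty$ is

$$|dH|^2+|\operatorname{Ad}(\exp(-H))\,n^{-1}dn|^2 .$$

At the points in question, Ad(exp(−H)) expands every positive root space by at least $e^{cs}$. So $e^{H_1}+|\zeta|^2$ has gradient at most $Ce^{-cs}$ there, while its value is at least 1/e. The other coordinates of Π are 1-Lipschitz. Hence the r-dimensional Jacobian of Π is at most $Ce^{-cs}$ at these points. The area formula gives $\operatorname{vol}T\ge c\,e^{cs}\operatorname{vol}O$. ∎

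## 8. The corollaries

### Proof of Corollary D

Theorem B, applied to balls, shows that Γ is undistorted up to dimension r−1. The sphere $\Sigma_s$ bounds a ball of volume at most $Cs^r$ in X. So Theorem C shows that Γ is not undistorted up to dimension r.

By Theorem A and Brown's criterion [Br], Γ is of type $F_{r-1}$. This also gives a new proof of the main theorem of [BKW]. Over number fields, Γ is of type $F_\infty$ by the theorem of Borel and Serre.

When Γ is of type $F_k$, let Y be a (k−1)-connected simplicial complex with a free cocompact Γ-action. The standard proof of the quasi-isometry invariance of filling functions [AWP] transfers spheres, cycles and fillings of dimension at most k between Y and the spaces X(a):

* Geodesic coning gives a Lipschitz map Y → X(a₀).
* A partition of unity maps X(a) to a Rips complex of Γ. One deforms into the k-skeleton of that complex, which maps to Y.

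These operations multiply volumes by at most a constant depending on a. A round trip changes a (k−1)-sphere or cycle by a homotopy of proportional volume, lying in Y or in a fixed X(a′).

The CAT(0) space X satisfies the Euclidean isoperimetric inequality for cycles ([We]; see also [Le]). Theorem B therefore gives $\mathrm{FV}^k_\Gamma\preccurlyeq V^{k/(k-1)}$ for 2 ≤ k ≤ r−1. If r ≥ 3, applying Theorem B to geodesic cones over loops gives $\delta^1_\Gamma\preccurlyeq V^2$. For k ≥ 3 one has $\delta^{k-1}_\Gamma\preccurlyeq\mathrm{FV}_\Gamma^k$; see [ABDY].

For the matching lower bounds, intersect $\Sigma_s$ with a k-plane of $\mathcal F$ through x′. This gives a (k−1)-sphere in X(a) of volume at most $Cs^{k-1}$ that encloses a flat k-ball of radius s. Nearest point projection to the plane shows that every filling has volume at least $cs^k$.

The bound on $\mathrm{FV}^r_\Gamma$ follows from Theorem C, since $\Sigma_s$ has volume at most $Cs^{r-1}$. ∎

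### Proof of Corollary E

Apply Theorem A with k = 1 and a = 0 to the pair γ₁o, γ₂o and the point w = γ₀o. We get a path in X(a′) of length at most C d(γ₁o,γ₂o). Divide it into steps of length at most 1, and replace the division points by nearby orbit points.

This gives a path from γ₁ to γ₂ with at most C d(γ₁o,γ₂o) + 1 edges in the Cayley graph for the finite set {γ ∈ Γ : |γ| ≤ 2a′+1}. So this set generates Γ, and the orbit map is a quasi-isometric embedding, which recovers [LMR]. The distance estimate of Theorem A now says that the path stays at word distance at least d(γ₀,{γ₁,γ₂})/C − C from γ₀. Thus Γ has linear divergence.

Every asymptotic cone of Γ is bi-Lipschitz to an asymptotic cone Ω of Γo. This is also the cone of X(a), for every a. Fix $w=(w_n)\in\Omega$.

For each n, use Theorem A inductively to assign a singular simplex in a fixed X(a₁) to every ordered tuple of at most r points of Γo, compatibly with faces. Its Lipschitz constant is at most C times the diameter of the tuple. If the tuple is at distance t from $w_n$, then the simplex is at distance at least t/C − C from $w_n$.

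Choose a representing sequence for each point of Ω and take limits. Every tuple of at most r points of Ω then spans a simplex in Ω, compatibly with faces. The diameter of this simplex is at most C times that of the tuple, and it misses w if its vertices do.

Let $\alpha:S^{k-1}\to\Omega$ be continuous, with k ≤ r−1. Take a locally finite triangulation of the open k-ball whose mesh tends to 0 at the boundary, and order its vertices. Send each vertex to the value of α at a nearest boundary point, and fill in the simplices as above. By the diameter bound, this extends α continuously over the closed ball. The extension misses w if α does. ∎
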